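\documentclass[leqno,11pt]{article}
\usepackage[T1]{fontenc}
\usepackage[letterpaper]{geometry}
\usepackage{amsmath,amssymb,amsthm,mathrsfs,slashed}

\numberwithin{equation}{section}
\newtheorem{theorem}[equation]{Theorem}
\newtheorem{prop}[equation]{Proposition}
\newtheorem{lemma}[equation]{Lemma}
\newtheorem{cor}[equation]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[equation]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[equation]{Remark}
\newtheorem{convention}[equation]{Convention}

\newcommand{\R}{\mathbf{R}}
\newcommand{\C}{\mathbf{C}}
\newcommand{\bH}{\mathbf{H}}
\newcommand{\bL}{\mathbf{L}}
\newcommand{\rd}{\mathrm{d}}
\newcommand{\SU}{\mathrm{SU}}
\newcommand{\vol}{\mathrm{vol}}
\newcommand{\sL}{\mathscr{L}}
\newcommand{\sU}{\mathscr{U}}
\newcommand{\sB}{\mathscr{B}}
\newcommand{\sW}{\mathscr{W}}
\newcommand{\sE}{\mathscr{E}}
\newcommand{\sO}{\mathscr{O}}
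\newcommand{\fX}{\mathfrak{X}}
\newcommand{\fY}{\mathfrak{Y}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\slD}{\slashed{D}}
\newcommand{\ts}{\tilde\sigma}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\Tr}{Tr}
\DeclareMathOperator{\Hom}{Hom}
\renewcommand{\Re}{\operatorname{Re}}

\title{Bubbling of $G_2$--instantons along arbitrary\\ associative submanifolds}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
\noindent
Let $P$ be any compact connected associative submanifold of a compact $G_2$--manifold with $b_1=0$ and $b_2>0$. We prove that, after an arbitrarily $C^\infty$--small perturbation through tamed $G_2$--structures, $P$ is the bubbling locus of a sequence of irreducible, unobstructed $\SU(2)$ $G_2$--instantons. Thus the bubbling walls predicted by Donaldson and Segal exist for every associative, and they are dense.
\end{abstract}

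\section{Introduction}

Let $Y$ be a compact $7$--manifold with a $G_2$--structure, recorded by its positive $4$--form $\psi$. A connection $A$ is a $G_2$--instanton if
\[
F_A\wedge\psi=0.
\]
Donaldson and Thomas \cite{DT} proposed to count these connections. Donaldson and Segal \cite{DS} enlarged the setting from torsion-free to \emph{tamed} $G_2$--structures; see Definition~\ref{Def_Tamed}. These form an infinite-dimensional family in which instantons still obey an a priori energy bound. The main obstacle to counting is that instantons can degenerate as $\psi$ varies. The accepted picture of bubbling rests on the following work.
\begin{itemize}
\item Tian \cite{Tian} proved that the energy which is lost in the limit concentrates on a possibly singular associative submanifold $P$.
\item Donaldson--Segal \cite{DS} and Haydys \cite{Haydys} explained that the ASD instantons bubbling off transversely should form a \emph{Fueter section} over $P$. Such sections are expected to exist only on hypersurfaces, or \emph{walls}, in the space of $G_2$--structures.
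\item Walpuski \cite{Wal17} proved that, along a path of torsion-free $G_2$--structures, an acyclic instanton, an unobstructed associative and an unobstructed Fueter section can be glued to a bubbling family.
\end{itemize}
None of this says that the walls are there. Indeed, it is pointed out in \cite{Wal17} that no example of the required input was known. Which associatives are bubbling loci, and how frequent are the walls? We show that if $b_1=0<b_2$, then every associative occurs, and its walls come arbitrarily close to every tamed structure.

\begin{theorem}\label{Thm_A}
Let $Y$ be a compact, connected, oriented $7$--manifold with $b_1(Y)=0$. Suppose we are given:
\begin{itemize}
\item a Hermitian line bundle $\sL$ with $c_1(\sL)\neq0$ in $H^2(Y,\R)$,
\item a tamed $G_2$--structure $\psi$ and a $C^\infty$--neighbourhood $\sU$ of $\psi$, and
\item a compact, connected, embedded associative submanifold $P$ of $(Y,\psi)$.
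\end{itemize}
Then for every sufficiently large integer $k$ there are tamed $G_2$--structures $\psi_i\to\psi_\infty$ in $\sU$, all cohomologous to $\psi$ and having $P$ as an associative, and connections $A_i$ on an $\SU(2)$--bundle with $c_2=\mathrm{PD}[P]-k^2c_1(\sL)^2$, such that:
\begin{itemize}
\item $A_i$ is an irreducible, unobstructed $G_2$--instanton over $(Y,\psi_i)$.
\item Up to gauge, $A_i$ converges smoothly on compact subsets of $Y\setminus P$ to the abelian instanton $B$ on $\sL^k\oplus\sL^{-k}$. At each point of $P$ an ASD instanton of charge one bubbles off transversely, and
\[
|F_{A_i}|^2\vol\rightharpoonup|F_B|^2\vol+8\pi^2\delta_P .
\]
\end{itemize}
If $P$ is unobstructed and $U\subset Y\setminus P$ is any non-empty open set, then one can arrange that $\psi_i=\psi$ outside $U$.
\end{theorem}

The theorem applies to every compact manifold with holonomy $G_2$ and $b_2>0$. For associatives in Joyce's examples see, e.g., \cite{DPW}. In that case the last assertion gives a converse to Tian's theorem for the \emph{unperturbed} metric: every compact connected unobstructed associative is a bubbling locus on the complement of an arbitrarily small ball.

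Since the $A_i$ are unobstructed, they survive further perturbations. This has the following consequence, in which $B_k$ denotes the abelian instanton on $\sL^k\oplus\sL^{-k}$.

\begin{cor}\label{Cor_B}
Let $Y$ and $\sL$ be as above. For a residual set of tamed $G_2$--structures the following holds. For every compact connected unobstructed associative $P$ there are $k_n\to\infty$ and irreducible, unobstructed $G_2$--instantons $A_n$ with $c_2=\mathrm{PD}[P]-k_n^2c_1(\sL)^2$ such that $(|F_{A_n}|^2-|F_{B_{k_n}}|^2)\vol$ converges to $8\pi^2\delta_P$ as a distribution.
\end{cor}

The mechanism is as follows. A Fueter section of charge one is a nowhere vanishing harmonic spinor on $P$ twisted by $\sL^k$. A perturbation of $\psi$ far from $P$ changes the abelian instanton along $P$, and its effect on the Dirac operator is magnified by $k$. The resulting spectral flow grows like $k^2$, so walls must be crossed. The work lies in making the crossing non-degenerate by perturbing $\psi$ alone, and in gluing to a reducible limit in the presence of torsion. The key to non-degeneracy is a convexity property of $\mathfrak g_2$, Lemma~\ref{Lem_Exposed}.

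\begin{remark}
The $\psi_i$ are tamed, but we do not claim that they are torsion-free. We say nothing about $b_2=0$, about singular bubbling loci, or about the existence of an invariant count.
\end{remark}

\begin{remark}
Our gluing follows the scheme of \cite{Wal17}, whose theorem we cannot apply because it requires a torsion-free family and an irreducible limit. We use the ADHM formula \cite{ADHM} for the pregluing. The heat kernel argument for the spectral flow is Taubes' \cite{Taubes}. The perturbation arguments for harmonic spinors are in the spirit of \cite{Maier,Hermann}, and those for instantons in the spirit of \cite{FU} and \cite[Section 4.3]{DK}. Bubbling families on non-compact manifolds with symmetry were found by Lotay and Oliveira \cite{LO}.
\end{remark}

\section{Review of geometry on tamed $G_2$--manifolds}

A positive $4$--form $\psi$ on the oriented manifold $Y$ determines a metric and the $3$--form $\phi=*\psi$. Set
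\[
\Lambda^2_{14}:=\{\alpha:\alpha\wedge\psi=0\}=\{\alpha:*\alpha=-\alpha\wedge\phi\}\cong\mathfrak g_2 .
\]
A non-zero element of $\Lambda^2_{14}$ has rank $4$ or $6$. Wedging with it is injective on $1$--forms and, if the rank is $6$, also on $2$--forms.

\begin{definition}\label{Def_Tamed}
We call $\psi$ \emph{tamed} if $\rd\psi=0$ and there is a closed $3$--form $\tau$ with $\alpha\wedge\alpha\wedge\tau<0$ for all non-zero $\alpha\in\Lambda^2_{14}$.
\end{definition}

This is an open condition on closed $4$--forms. Torsion-free structures are tamed by $\tau=\phi$.

\subsection{Gauge theory}

The deformations of an instanton $A$ are governed by the self-dual elliptic complex
\[
\Omega^0\xrightarrow{\rd_A}\Omega^1\xrightarrow{\psi\wedge\rd_A}\Omega^6\xrightarrow{\rd_A}\Omega^7
\]
of forms with values in the adjoint bundle. We call $A$ \emph{unobstructed} if $H^1$, or equivalently $H^2$, vanishes. For any connection $A$ the operator
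\[
L_A(\xi,a):=\big(\rd_A^*a,\ \rd_A\xi+*(\rd_Aa\wedge\psi)\big)
\]
is self-adjoint and elliptic. If $A$ is an instanton, then $\ker L_A=H^0\oplus H^1$. On $\mathfrak{su}(2)$ we use the norm $|\xi|^2=-\tr\xi^2$.

\begin{theorem}[B\"ar \cite{Bar}]\label{Thm_Bar}
On a connected $n$--manifold, the zero set of a non-zero solution of a linear equation of Dirac type (a Dirac operator plus a term of order zero) is countably $(n-2)$--rectifiable. In particular, its complement is connected and dense.
\end{theorem}

This applies to every bundle-valued $2$--form $G$ with $\rd_AG=0$ and $G\wedge\psi=0$, because $*G=-G\wedge\phi$ makes $\rd_A^*G$ an expression of order zero in $G$.

\begin{lemma}\label{Lem_Exposed}
Let $F,G,\alpha_1,\dots,\alpha_n\in\Lambda^2_{14}\R^7$, and suppose that $F$ has rank $6$. If $\sum_i\alpha_i\wedge\alpha_i+F\wedge G=0$, then each $\alpha_i$ is a multiple of $F$.
\end{lemma}

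\begin{proof}
Let a symmetric matrix $S$ act on forms as a derivation. Applying it to $\phi\wedge\alpha\wedge\alpha'=-\langle\alpha,\alpha'\rangle\vol$ gives, for $\alpha,\alpha'\in\Lambda^2_{14}$,
\[
S\phi\wedge\alpha\wedge\alpha'=\big(2\langle S\alpha,\alpha'\rangle-\tr S\,\langle\alpha,\alpha'\rangle\big)\vol .
\]
Hence $\langle S\alpha,\alpha'\rangle$ is a linear function of $\alpha\wedge\alpha'$, and the hypothesis yields $\sum_i\langle S\alpha_i,\alpha_i\rangle+\langle SF,G\rangle=0$.

After conjugating in $G_2$, and changing the signs of $F$ and $G$ if necessary, we have $\R^7=\R e_0\oplus\C^3$ and $F=\sum_j\ell_j\omega_j$. Here $\omega_j$ is the area form of the $j$th line, $\ell_1,\ell_2>0$ and $\ell_3=-\ell_1-\ell_2$. Let $S$ be $1/\ell_j$ on the $j$th line and $s_0$ on $e_0$. Then $SF=2\sum_j\omega_j=\pm2i(e_0)\phi$ is orthogonal to $\Lambda^2_{14}$. So $q(\alpha):=\langle S\alpha,\alpha\rangle$ descends to $\Lambda^2_{14}/\R F$, and $\sum_iq(\alpha_i)=0$.

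The elements with $i(e_0)\alpha=0$ form $\mathfrak{su}(3)$. Write such an element as $\sum_jx_j\omega_j+\sum_{i<j}\alpha_{ij}$ with $\sum_jx_j=0$. Then
\[
q(\alpha)=2\Big(\frac{x_1^2}{\ell_1}+\frac{x_2^2}{\ell_2}-\frac{(x_1+x_2)^2}{\ell_1+\ell_2}\Big)+\sum_{i<j}\Big(\frac1{\ell_i}+\frac1{\ell_j}\Big)|\alpha_{ij}|^2 ,
\]
which is positive definite on $\mathfrak{su}(3)/\R F$. The parameter $s_0$ enters $q$ through the term $s_0|i(e_0)\alpha|^2$. Thus for large $s_0$ the form $q$ is positive definite on $\Lambda^2_{14}/\R F$.
\end{proof}

\begin{lemma}\label{Lem_UCP}
Over a connected open set let $F$ be a nowhere vanishing section of $\Lambda^2_{14}$. Let $G$ and $a$ be a $2$--form and a $1$--form with values in a Euclidean bundle with metric connection. Suppose that
\[
G\wedge\psi=0,\qquad\langle G,F\rangle=0,\qquad\rd G=F\wedge a,\qquad|\rd a|\le c|G|\ \text{ locally}.
\]
If $G$ vanishes on a non-empty open subset, then $G=0$ and $a=0$.
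\end{lemma}

\begin{proof}
The third equation gives $|a|\le c|\nabla G|$ locally. The first and third express $\rd^*G$ algebraically in terms of $a$ and $G$. Hence
\[
\nabla^*\nabla G=\Lambda(F,\nabla a)+O(|G|+|\nabla G|)
\]
for a universal bilinear map $\Lambda$. The skew part of $\nabla a$ contributes $O(|G|)$. To evaluate $\Lambda$ on the symmetric part, take $F$ constant on $\R^7$, $G=fF$ and $a=\rd f$; the result is a multiple of $F$. So the component of $\nabla^*\nabla G$ orthogonal to $F$ is $O(|G|+|\nabla G|)$. Differentiating $\langle G,F\rangle=0$ twice gives the same bound for the component along $F$. Now apply Aronszajn's unique continuation theorem \cite{Aronszajn}.
\end{proof}

\begin{cor}\label{Cor_UCP}
\leavevmode
\begin{enumerate}
\item Let $A$ be an instanton on a line bundle, with curvature $iF\neq0$. Let $\fa$ be a $1$--form with values in this bundle, with $\rd_A\fa\wedge\psi=0$ and $\rd_A^*\fa=0$. If $\rd_A\fa$ is pointwise a multiple of $F$ on a non-empty open set, then $\fa=0$.
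\item Let $A$ be an $\SU(2)$--instanton. If $F_A\colon\Lambda^2TY\to\mathfrak{su}(2)$ has rank at most one on a non-empty open set, then it has rank at most one everywhere.
\end{enumerate}
\end{cor}

\begin{proof}
(1) On the connected set $\{F\neq0\}$ choose $f$ such that $G:=\rd_A(\fa-\rd_Af)$ is orthogonal to $F$. Lemma~\ref{Lem_UCP} with $a=i(\fa-\rd_Af)$ shows that $\fa=\rd_Af$ there. The zero set of $F$ has vanishing $6$--dimensional measure, so $f$ extends to a Lipschitz section. Hence $\|\fa\|_{L^2}^2=\langle\rd_A^*\fa,f\rangle=0$.

(2) Near a point where the rank is one, $F_AF_A^*$ has a simple top eigenvalue with unit eigenvector $f$. Write $F_A=F\otimes f+G$, where $G$ has values in $f^\perp$ and $\langle G,F\rangle=0$. By the Bianchi identity, Lemma~\ref{Lem_UCP} applies with $a=-\rd_Af$, whose derivative in $f^\perp$ is $-[G,f]$. So the interior of the set where the rank is one is closed in the connected dense set $\{F_A\neq0\}$.
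\end{proof}

\subsection{Associative submanifolds}

Let $P$ be a compact associative submanifold. We identify a tubular neighbourhood with part of $NP$ by the exponential map, write $y$ for the fibre coordinate and set $r=|y|$. A metric connection on $NP$ splits forms into types (horizontal, vertical). The vertical projection is the $NP$--valued $1$--form $\rd y$. Along $P$ the form $\psi$ equals
\[
\psi_0=\vol_{NP}-e^{23}\wedge\omega_1-e^{31}\wedge\omega_2-e^{12}\wedge\omega_3,
\]
where $(e_i)$ is an oriented orthonormal frame of $P$ and the $\omega_i$ span $\Lambda^+N^*P$. Define the Clifford multiplication $\gamma_i=\gamma(e_i)$ on $NP$ by
\begin{equation}\label{Eq_Gamma}
*(e^i\wedge a\wedge\psi_0)=-a\circ\gamma_i\quad\text{for }a\in N^*P .
\end{equation}
Choose a spin structure on $P$, with spinor bundle $S$. Then $NP=\Hom_\bH(W,S)$ for a quaternionic line bundle $W$, and $\gamma$ acts through $S$. The $2$--form $\rd y^*\wedge\rd y$ is anti-self-dual.

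\begin{prop}\label{Prop_Normal}
Suppose that $\rd\psi=0$. There are connections on $S$ and $W$ such that:
\begin{enumerate}
\item $\slD:=\sum_i\gamma_i\nabla_i$ is the usual Dirac operator plus a real function.
\item $\alpha\wedge\psi=O(r^2)|\alpha|$ for every vertical anti-self-dual $2$--form $\alpha$.
\item The linearisation of the associative equation is $\pm\slD$, acting on $\Gamma(NP)$.
\end{enumerate}
\end{prop}

\begin{proof}
Write $\psi=\psi_0+\psi_1+O(r^2)$ with $\psi_1$ linear in $y$. For the Levi-Civita connection on $NP$, the form $\psi_1$ is the sum of $\nabla_y\psi$ and the shape operator acting on the horizontal slots of $\psi_0$. Since $\nabla_y\psi$ is the product of a $1$--form with $\phi$, the component $\psi_1^{2,2}$ lies in $\Lambda^2T^*P\otimes\Lambda^+N^*P$. This component does not depend on the connection, because $\psi_0^{1,3}=0$.

Define an endomorphism $T$ by $\psi_1(e_1,e_2,e_3,v)=\langle Ty,v\rangle$. The associative equation is $\psi(e_1,e_2,e_3,\cdot)=0$, and for any connection its linearisation is $T\pm\sum_i\gamma_i\nabla_i$. This operator is self-adjoint: it is the Hessian of the functional which integrates the closed form $\psi$ over the region swept out by a deformation of $P$.

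Take the spin connection on $S$ and any connection on $W$. Then $T$ is symmetric. Every symmetric endomorphism has the form $\sum_i\gamma_i(m\gamma_i+\theta_i)$ with $m\in\R$ and $\theta_i\in\mathfrak{sp}(W)$. Changing the two connections by such terms we achieve $T=0$, that is, $\psi_1^{3,1}=0$. All three assertions follow.
\end{proof}

We call $P$ \emph{unobstructed} if $\slD$ is invertible on $\Gamma(NP)$. Adding $\frac s2\rd(\chi r^2\vol_P)$ to $\psi$, with $\chi$ a cut-off function, keeps $P$ associative and shifts this operator by $\pm s$. So in proving Theorem~\ref{Thm_A} we may, and do, \emph{assume that $P$ is unobstructed}. All further perturbations will be supported in a given open set $U\subset Y\setminus P$.

\section{Abelian instantons}

Let $\psi$ be tamed. If a real $1$--form satisfies $\rd a\wedge\psi=0$, then $\int\rd a\wedge\rd a\wedge\tau=0$ forces $\rd a=0$. Since $b_1=0$, the trivial connection is unobstructed. Hence every closed current $j$ of degree $6$ has a \emph{potential} $\beta_j$:
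\[
\rd\beta_j\wedge\psi=j .
\]
Off the support of $j$, the form $\rd\beta_j$ is a smooth closed section of $\Lambda^2_{14}$.

It follows that $\sL$ carries an instanton, unique up to gauge and depending smoothly on $\psi$. Denote its curvature by $iF$. By Theorem~\ref{Thm_Bar}, $F$ is non-zero on a dense set. If $\psi$ varies in the direction $\rd\eta$, then the instanton varies by $ib$, where $b=b(\eta)$ solves $\rd b\wedge\psi=-F\wedge\rd\eta$. Integration by parts gives
\begin{equation}\label{Eq_Duality}
\int_Yj\wedge b(\eta)=-\int_Y\rd\beta_j\wedge F\wedge\eta .
\end{equation}

\begin{prop}\label{Prop_Rank}
There are arbitrarily small $\eta\in\Omega^3_c(U)$ such that the instanton for $\psi+\rd\eta$ has curvature of rank $6$ somewhere in $U$.
\end{prop}

\begin{proof}
Otherwise $F^3=0$ and $F^2\wedge\rd b(\eta)=0$ on $U$ for all $\eta\in\Omega_c^3(U)$. Choose a ball $U'\subset U$ on which $F$ has rank $4$. There $\ker F$ defines a foliation with $3$--dimensional leaves.

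For $\zeta\in\Omega^1_c(U')$ set $j=\rd\zeta\wedge F^2$. The left-hand side of \eqref{Eq_Duality} vanishes, so $\rd\beta_j\wedge F=0$ on $U'$. Contracting with $v\in\ker F$ gives $i(v)\rd\beta_j=0$. Thus the closed form $\rd\beta_j$ is basic, and along a fixed plaque it is determined by its value at one point. As $\zeta$ varies, $j=\rd\beta_j\wedge\psi$ therefore stays in a finite-dimensional space along this plaque. But $j$ determines the restriction of $\rd\zeta$ to the plaque, a contradiction.
\end{proof}

\begin{prop}\label{Prop_Control}
Let $U_0\subset Y\setminus P$ be a non-empty open set on which $F$ has rank $6$. Let $j\neq0$ be a closed current of degree $2$ on $P$. Then $\int_Pj\wedge b(\eta)\neq0$ for some $\eta\in\Omega^3_c(U_0)$.
\end{prop}

\begin{proof}
Regard $j$ as a current of degree $6$ on $Y$, and set $G=\rd\beta_j$. If the assertion fails, then $G\wedge F=0$ on $U_0$ by \eqref{Eq_Duality}. So $G$ vanishes on $U_0$, and hence on $Y\setminus P$ by Theorem~\ref{Thm_Bar}.

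Locally, then, $G=\sum_{|I|\le m}G_I\,\partial_y^I\delta(y)$, where the $G_I$ are distributions on $P$. For a conormal vector $\xi\ne0$ put $G(\xi)=\sum_{|I|=m}G_I\xi^I$. From $\rd G=0$ we get $\xi\wedge G(\xi)=0$. If $m\geq1$, then $G\wedge\psi=j$ gives $G(\xi)\wedge\psi=0$. Since $\Lambda^2_{14}$ has no elements of rank two, $G(\xi)=0$. So we may take $m=0$. Then the $2$--form $G_0$ is divisible by four independent covectors, and it vanishes. This contradicts $j\neq0$.
\end{proof}

\section{Fueter sections}\label{Sec_Fueter}

By Proposition~\ref{Prop_Rank} we may assume that $F$ has rank $6$ on the closure of a ball $U_0\Subset U$. By Proposition~\ref{Prop_Control}, applied to an exact $2$--form, we may also assume that $F|_P\neq0$.

Choose $\eta_n\in\Omega^3_c(U_0)$ with $\|\eta_n\|_{C^n}\le1$ which span a dense subspace. For $x\in X:=\ell^1$ set
\[
\eta_x:=\sum_nx_n\eta_n,\qquad\psi_x:=\psi+\rd\eta_x .
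\]
We regard tangent vectors to $X$ as $3$--forms. By Proposition~\ref{Prop_Control} there is an $\eta^\circ\in X$ with $\int_PF\wedge b(\eta^\circ)>0$. Fix a ball $\sB\subset X$ about $0$ so small that, for $x\in\sB$:
\begin{itemize}
\item $\psi_x$ is tamed and lies in $\sU$;
\item $F=F_x$ has rank $6$ on $U_0$; and
\item $\int_PF\wedge b(\eta^\circ)$ is bounded below by a positive constant.
\end{itemize}
None of these choices involves $k$.

Since $\psi_x=\psi$ near $P$, the connections of Proposition~\ref{Prop_Normal} do not depend on $x$. Let $\slD_x$ be the operator $\slD$ on $S\otimes_\C\sL^k$, twisted by the instanton for $\psi_x$. Its variation is $ik\gamma(b)$. Define the \emph{wall}
\[
\sW:=\{x\in\sB:\ker\slD_x\neq0\}.
\]

\begin{prop}\label{Prop_Wall}
For every sufficiently large $k$ there is an $x_*\in\sW$ such that:
\begin{enumerate}
\item $\ker\slD_{x_*}=\C\Psi$. Near $x_*$ the wall is the zero set of a smooth eigenvalue $\mu$ with $\rd\mu\neq0$.
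\item $\Psi$ vanishes nowhere.
\item The instanton on $\sL^{2k}$ has $H^0=H^1=0$.
\end{enumerate}
\end{prop}

In the language of \cite{Wal17}, the pair consisting of the zero section of $NP$ and $\pm\Psi$ is a Fueter section of charge one.

\begin{proof}
We proceed in four steps.

\medskip\noindent\textbf{Step 1.} \emph{The wall is crossed.}

Scale $\eta^\circ$ so that $x+s\eta^\circ\in\sB$ for $x\in\frac12\sB$ and $s\in[0,1]$. We claim that for large $k$ each of these segments meets $\sW$. Write $D_s$ for the operators along a segment. Rescaling $P$ by $\sqrt k$ and using Mehler's formula, as in \cite{Bismut}, one has the standard asymptotics
\[
e^{-D_s^2/k}(q,q)=\Big(\frac k{4\pi}\Big)^{3/2}\frac{|F|_P|}{\sinh|F|_P|}\exp\big(\pm i\gamma(*F|_P)\big)+o(k^{3/2}),
\]
uniformly in $q\in P$, $s$ and $x$. The real function in Proposition~\ref{Prop_Normal}(1) disappears in the rescaling.

Set $g(z)=-\operatorname{sign}(z)\int_{|z|}^\infty e^{-u^2}\rd u$ and $\Theta(s)=\Tr g(D_s/\sqrt k)$. Since $|g(z)|\le e^{-z^2}$, we have $\Theta=O(k^{3/2})$. If no $D_s$ has a kernel, then $\Theta$ is differentiable and
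\[
\Theta'(s)=k^{-1/2}\Tr\big(ik\gamma(b)e^{-D_s^2/k}\big)=\pm\frac{2k^2}{(4\pi)^{3/2}}\int_PF\wedge b(\eta^\circ)+o(k^2).
\]
These two statements are incompatible for large $k$. From now on $k$ is fixed.

\medskip\noindent\textbf{Step 2.} \emph{We arrange (1).}

For $\Psi\in\ker\slD_x$ define a $2$--form $j(\Psi)$ by $\int_Pb\wedge j(\Psi)=\int_P\langle i\gamma(b)\Psi,\Psi\rangle$. It has norm $|\Psi|^2$. It is closed, because $i\gamma(\rd f)\Psi=\slD_x(if\Psi)$.

Suppose that $\dim_\C\ker\slD_x=\ell\geq2$. We claim that the forms $j(\Psi)$ span a space of dimension at least two. If not, then, since $j$ does not vanish on the connected set $\ker\slD_x\setminus\{0\}$, there are independent $\Psi_1,\Psi_2$ with $j(\Psi_1)=j(\Psi_2)$. On an open set $\Psi_2=e^{i\theta}\Psi_1$. The Dirac equation gives $\rd\theta=0$, which contradicts unique continuation.

Near $x$, the set where the kernel has dimension $\ell$ is the zero set of the Hermitian matrix obtained by restricting $\slD$ to its $\ell$ small eigenvalues. By the claim and Proposition~\ref{Prop_Control}, the derivative of this matrix has rank at least two. Thus the points with $\ell\geq2$ lie in countably many submanifolds of codimension two. By the Sard--Smale theorem, some segment from Step 1 avoids them. This gives a point of $\sW$ with $\ker\slD_x=\C\Psi$ and $\|\Psi\|_{L^2}=1$. There
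\begin{equation}\label{Eq_dmu}
\rd\mu(\eta)=k\int_Pj(\Psi)\wedge b(\eta)=-k\int_Y\rd\beta_{j(\Psi)}\wedge F\wedge\eta ,
\end{equation}
which is non-zero by Proposition~\ref{Prop_Control}. From now on $\sW$ denotes the smooth hypersurface $\mu^{-1}(0)$ near this point.

Combining \eqref{Eq_dmu} with Lemma~\ref{Lem_Exposed} gives the following fact, which we will use twice.
\begin{equation}\label{Eq_Key}
\parbox{0.85\textwidth}{If $G$ and the components $\alpha_i$ of a bundle-valued $2$--form are sections of $\Lambda^2_{14}$, and $\int(\sum_i\alpha_i\wedge\alpha_i+F\wedge G)\wedge\eta=0$ for all $\eta\in T_x\sW$, then each $\alpha_i$ is pointwise a multiple of $F$ on $U_0$.}
\end{equation}
Indeed, on $U_0$ the $4$--form in brackets is a constant multiple of $F\wedge\rd\beta_{j(\Psi)}$, and $\rd\beta_{j(\Psi)}\in\Lambda^2_{14}$ there.

\medskip\noindent\textbf{Step 3.} \emph{We arrange (2).}

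The spinor bundle has real rank $4>3$. So it suffices to show that $(x,q)\mapsto\Psi_x(q)$ is transverse to the zero section on $\sW\times P$. Suppose that $\Psi(q)=0$ and that a spinor $v$ at $q$ satisfies $\Re\langle\dot\Psi(q),v\rangle=0$ for all variations tangent to $\sW$. Since $\Psi(q)=0$, there is an integrable spinor $\Gamma$ with $\slD_x\Gamma=v\delta_q$. From $\slD_x\dot\Psi=-ik\gamma(b)\Psi$ we get
\[
\Re\int_P\langle i\gamma(b)\Psi,\Gamma\rangle=0\quad\text{for }b=b(\eta),\ \eta\in T_x\sW .
\]
After subtracting a real multiple of $\Psi$ from $\Gamma$, this holds for all $\eta\in X$. The left-hand side vanishes for exact $b$, again because $\Psi(q)=0$. By Proposition~\ref{Prop_Control} it vanishes for all $b\in\Omega^1(P)$.

Hence $\Gamma=if\Psi$ with $f$ real, wherever $\Psi\neq0$. The Dirac equation gives $\rd f=0$. By unique continuation $\Gamma$ is a constant multiple of $\Psi$, so $v=0$.

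\medskip\noindent\textbf{Step 4.} \emph{We arrange (3).}

We have $H^0=0$ because $F\neq0$. Among the points of $\sW$ satisfying (2), choose $x_*$ at which $\dim H^1$ is minimal. This dimension is then locally constant on $\sW$. So any harmonic representative $\fa$ at $x_*$ extends to a smooth family over $\sW$. Differentiate the identity $\Re\int\bar\fa\wedge\rd_A\fa\wedge\psi_x=0$ in a direction $\eta\in T_{x_*}\sW$. The variation of $\fa$ does not contribute. With the real $2$--form $w=i\bar\fa\wedge\fa$, for which $j=w\wedge\psi_{x_*}$ is closed, we obtain from \eqref{Eq_Duality}
\begin{align*}
0&=\Re\int\bar\fa\wedge\rd_A\fa\wedge\rd\eta-2k\int j\wedge b(\eta)\\
&=\int\Big(\Re\big(\overline{\rd_A\fa}\wedge\rd_A\fa\big)+2kF\wedge(\rd\beta_j-w)\Big)\wedge\eta .
\end{align*}
Since $\rd\beta_j-w\in\Lambda^2_{14}$, it follows from \eqref{Eq_Key} that $\rd_A\fa$ is a multiple of $F$ on $U_0$. By Corollary~\ref{Cor_UCP}(1), $\fa=0$.
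\end{proof}

\section{Pregluing construction}

Fix $\eta^\bullet\in X$ with $\rd\mu(\eta^\bullet)\neq0$ at $x_*$. For $x\in\sW$ near $x_*$ we will glue along the path $\psi_t:=\psi_x+t\,\rd\eta^\bullet$. From here on $\psi$ means $\psi_x$.

\begin{convention}
The gluing parameter $\lambda>0$ is small. Constants $c$ are independent of $\lambda$, of small $t$, and of $x$ near $x_*$. The Hodge star and all adjoints are those of $\psi$.
\end{convention}

Regard $E=\sL^k\oplus\sL^{-k}$ as a quaternionic line bundle. Let $B_t$ be its abelian instanton for $\psi_t$, and let $\sigma=\operatorname{diag}(i,-i)$. Then $B_t=B_0+\nu_t\sigma$ for a real $1$--form $\nu_t$. By $b_1=0$ and Proposition~\ref{Prop_Wall}(3),
\begin{equation}\label{Eq_KerB}
\ker L_{B_0}=\R\sigma .
\end{equation}
Over $P$ we have $S\otimes\sL^k=\Hom_\bH(E,S)$, with $\Psi\sigma=\pm i\Psi$. Set
\[
V:=\Hom_\bH(W\oplus E,S)=NP\oplus(S\otimes\sL^k).
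\]
Let $\slD_t$ be the Dirac operator on $V$ for $B_t$, and write $\slD=\slD_0$ and $\dot\slD=\partial_t\slD_t|_{t=0}$. Since $P$ is unobstructed,
\begin{equation}\label{Eq_KerD}
\ker\slD=\R\Psi\oplus\R\Psi\sigma\qquad\text{and}\qquad\langle\dot\slD\Psi,\Psi\rangle_{L^2}\neq0 .
\end{equation}

Fix a tubular neighbourhood $\{r<3r_0\}$ disjoint from $\bar U_0$. On it, pull back $S$ and $W$, and identify $E$ with a pullback by radial parallel transport. We gauge $B_t$ so that $\nu_t$ has no radial component there. Then $B_t$ differs from the pullback of $B_t|_P$ by $O(r)$. Let $\chi(r)$ be a cut-off function equal to $1$ for $r\le r_0$ and to $0$ for $r\geq2r_0$. Define
\[
M:=(y,\lambda\chi\Psi)\colon W\oplus E\to S,\qquad h:=(MM^*)^{-1}=(r^2+\lambda^2\chi^2|\Psi|^2)^{-1}.
\]
This makes sense because $\Psi$ vanishes nowhere. The kernel of $M$ equals $E$ where $\chi=0$, so it extends to an $\SU(2)$--bundle $E_\lambda$ over $Y$. Let $p=1-hM^*M$ be the projection onto it. Let $A_t$ be the connection on $E_\lambda$ obtained by projecting the connection on $W\oplus E$ given by $B_t$. Its curvature is
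\begin{equation}\label{Eq_Curv}
F_{A_t}=p(F_W\oplus F_{B_t})p+h\,p\,\nabla M^*\wedge\nabla M\,p,\qquad\nabla M=(\rd y,\lambda\nabla(\chi\Psi)).
\end{equation}
Setting $\ts:=p(0\oplus\sigma)p$, we have $A_t=A_0+\nu_t\ts$.

For $s\in\Gamma(V)$ put $\dot M=\lambda\chi s$. Abbreviating $(\rd y,0)$ to $\rd y$, define
\[
\iota s:=h\,p(\dot M^*\nabla M-\nabla M^*\dot M)p,\qquad\kappa s:=h\,p(\dot M^*\rd y-\rd y^*\dot M)p ,
\]
where $\nabla$ refers to $B_0$. Applying \eqref{Eq_Curv} to $M+\tau\dot M$ over $\R\times Y$ shows that $\iota s$ is the variation of $A_0$ induced by $\dot M$. In particular, $\rd_{A_0}\iota s$ is the variation of the curvature. Directly from the definitions,
\begin{equation}\label{Eq_Identities}
\rd_{A_t}\ts=\iota(\Psi\sigma)\qquad\text{and}\qquad(\kappa s)\circ\gamma_i=-\kappa(\gamma_is).
\end{equation}

On a fibre $N_qP$, omit $\chi$ and use the trivial connection on $W\oplus E$. The construction then gives the ASD instanton $I$ of charge one and scale $\lambda|\Psi(q)|$. Let $\delta_I=(\rd_I^*,\rd_I^+)$. The form $\kappa s$ is a variation of ASD instantons, so $\rd_I^+\kappa s=0$. By \eqref{Eq_Identities} also $\rd_I^*\kappa s=0$. The map $\kappa$ is injective: the second component of $s$ is detected by the $r^{-3}$ term at infinity, and the first acts by translation. The decaying kernel of $\delta_I$ is the tangent space to the $8$--dimensional framed moduli space. Hence $\kappa$ identifies $V_q$ with this kernel.

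\section{Weighted H\"older norms}

Let $\rho$ be $(r^2+\lambda^2)^{1/2}$ near $P$, and comparable to $1$ elsewhere. We write $O(\lambda^a\rho^{-b})$ for a tensor whose $j$th covariant derivative is bounded by $c_j\lambda^a\rho^{-b-j}$ for each $j$. Then
\begin{equation}\label{Eq_Sizes}
h=O(\rho^{-2}),\qquad p=O(1),\qquad\mathrm{pr}_Wp=O(\lambda\rho^{-1}).
\end{equation}
The quantities $h$ and $p$ are homogeneous functions of $M$, and $|M|\sim\rho$. So the bounds \eqref{Eq_Sizes} also hold for horizontal derivatives and for variations by $\dot M$, both of which change $M$ by $O(\lambda)$. In particular,
\begin{equation}\label{Eq_Kappa}
\kappa=O(\lambda^2\rho^{-3}),\qquad\nabla_i\kappa=O(\lambda^2\rho^{-3}),\qquad\iota-\kappa=O(\lambda^2\rho^{-2}).
\end{equation}
For $r\geq\lambda$, projection to $E$ identifies $A_t$ with $B_t+O(\lambda^2\rho^{-3})$.

Fix the H\"older exponent $\alpha=0.1$ and set
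\[
\|u\|_{j,\delta}:=\sum_{i\le j}\sup\rho^{\delta+i}|\nabla^iu|+\sup\rho^{\delta+j+\alpha}[\nabla^ju]_\alpha ,
\]
where the seminorm is taken over balls of radius a small fixed multiple of $\rho$. Weights add under products.

For $u=(\xi,a)\in\Omega^0\oplus\Omega^1$ define $\Pi u\in\Gamma(V)$ by
\[
\langle\Pi u(q),s\rangle:=\lambda^{-2}\int_{N_qP}\langle a|_{N_qP},\kappa s\rangle .
\]
By \eqref{Eq_Kappa}, the endomorphism $\Pi\iota$ of $V$ and its inverse are uniformly bounded in $C^1$. Set $\pi:=(\Pi\iota)^{-1}\Pi$, so that $\pi\iota=1$. Note that $\pi u$ depends only on the vertical part of $a$.

\begin{prop}\label{Prop_IotaPi}
For $j=0,1$ we have
\begin{align*}
\|\iota s\|_{j,\delta}&\le c\lambda^{\delta-1}\|s\|_{C^{j,\alpha}}&&\text{if }\delta\le3,\\
\|\pi u\|_{C^{0,\alpha}}&\le c\lambda^{0.9-\delta}\|u\|_{0,\delta}&&\text{if }\delta>1 .
\end{align*}
The second bound also holds if, in the definition of $\Pi$, $\kappa$ is replaced by any kernel that is $O(\lambda^2\rho^{-3})$.
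\end{prop}

\begin{proof}
The first bound follows from \eqref{Eq_Kappa}. For the second, $\int\rho^{-3-\delta}r^3\rd r\le c\lambda^{1-\delta}$ bounds the supremum. Comparing fibres at distance at most $c\lambda$ along horizontal lifts bounds the H\"older seminorm, at the cost of a factor $\lambda^{-\alpha}$.
\end{proof}

\section{Pregluing estimate}

Write $L=L_{A_0}$ and $e_t:=*(F_{A_t}\wedge\psi_t)$.

\begin{prop}\label{Prop_Error}
We have
\[
e_t=\iota(\slD_t\Psi)+O(\lambda^2\rho^{-2})\qquad\text{and}\qquad\partial_te_t=\iota(\partial_t\slD_t\Psi)+O(\lambda^2\rho^{-2}).
\]
Moreover, $L\iota s=\iota\slD s+Rs$, where $R$ is a first order operator with
\[
\|Rs\|_{0,2.1}\le c\lambda^{1.1}\|s\|_{C^{1,\alpha}}\qquad\text{and}\qquad\|\pi Rs\|_{C^{0,\alpha}}\le c\lambda^{0.8}\|s\|_{C^{1,\alpha}} .
\]
\end{prop}

\begin{proof}
For $r\geq r_0$ all the terms are $O(\lambda^2)$, so assume that $\chi=1$. By \eqref{Eq_Curv}, the form $F_{A_t}\wedge\psi_t$ is a sum of four terms, which we estimate using \eqref{Eq_Sizes}.
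\begin{enumerate}
\item Since $F_{B_t}\wedge\psi_t=0$, the first is $p(F_W\wedge\psi\oplus0)p=O(\lambda^2\rho^{-2})$.
\item By Proposition~\ref{Prop_Normal}(2), $h\,p\,\rd y^*\wedge\rd y\,p\wedge\psi=O(\lambda^2\rho^{-4})\cdot O(\rho^2)$.
\item The term quadratic in $\lambda\nabla\Psi$ is $O(\lambda^2\rho^{-2})$.
\item As $\nabla\Psi=\sum_ie^i\nabla_i\Psi+O(\rho)$, the mixed part of the curvature is $\sum_ie^i\wedge\kappa(\nabla_i\Psi)+O(\lambda^2\rho^{-2})$. Both $\psi$ and $*$ differ from their values along $P$ by $O(\rho)$. So by \eqref{Eq_Gamma} and \eqref{Eq_Identities} this part contributes $\kappa(\slD_t\Psi)+O(\lambda^2\rho^{-2})$ to $e_t$.
\end{enumerate}
This proves the formula for $e_t$. The same bounds hold after differentiating in $t$.

Now set $t=0$ and vary $M$ by $\lambda s$. Varying the coefficients $h$ and $p$ preserves the size of each error term. It does not affect $\kappa(\slD\Psi)$, which is zero for any $h$ and $p$. Varying $\nabla M$ by $\lambda\nabla s$ contributes $\kappa(\slD s)$ as in (4). Hence the $1$--form component of $Rs$ is linear in $(s,\nabla s)$ with coefficients $O(\lambda^2\rho^{-2})$.

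The $0$--form component is $\rd_{A_0}^*\iota s$. Its leading term is the fibrewise divergence of $\kappa s$, which vanishes. By \eqref{Eq_Kappa} the remaining coefficients are $O(\lambda^2\rho^{-3})$. Since $\pi$ ignores $0$--forms, the bounds on $R$ follow from Proposition~\ref{Prop_IotaPi}.
\end{proof}

\section{Linear estimates}

\subsection{The estimate on $\ker\pi$}

We use the following result about the model operator $L_I$ on $\R^3\times\R^4$.

\begin{prop}[{\cite[Appendix A]{Wal13}, \cite[Sections 3 and 8.1]{Wal17}}]\label{Prop_Model}
Let $I$ be the pullback of a finite energy ASD instanton on $\R^4$. Every solution of $L_Iu=0$ which decays uniformly in the $\R^4$--direction is the pullback of a $1$--form in $\ker\delta_I$.
\end{prop}

\begin{prop}\label{Prop_Transverse}
If $\pi w=0$, $\int_Y\langle w,\ts\rangle=0$ and $z\in\R$, then
\[
\|w\|_{1,1.1}+|z|\le c\|Lw+z\ts\|_{0,2.1}.
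\]
\end{prop}

\begin{proof}
Schauder estimates on balls of radius comparable to $\rho$ reduce the claim to a bound for $\sup\rho^{1.1}|w|+|z|$. If this bound fails, there are sequences with $\lambda\to0$ and $x\to x_*$ along which this quantity is $1$ and $\|Lw+z\ts\|_{0,2.1}\to0$. We pass to subsequences as needed.

Away from $P$ we obtain a limit with $L_{B_0}w+z\sigma=0$ and $|w|\le cr^{-1.1}$. Since $1.1<3$, the equation holds across $P$. The orthogonality to $\sigma$ passes to the limit. By \eqref{Eq_KerB} and self-adjointness, $z=0$ and $w=0$. So $\rho\to0$ at points where $\rho^{1.1}|w|\geq\frac12$. Rescale by $\rho$ around these points. There are two cases.

If $\rho/\lambda$ stays bounded, we obtain a non-zero solution of $L_Iw=0$ with $|w|\le c(1+|y|)^{-1.1}$. Since $1.1>1$, the condition $\pi w=0$ passes to the limit by dominated convergence. So $w$ is orthogonal to $\ker\delta_I$ on each fibre. This contradicts Proposition~\ref{Prop_Model}.

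If $\rho/\lambda\to\infty$, we obtain a non-zero solution of the flat equation on $\R^7\setminus\R^3$ with $|w|\le c|y|^{-1.1}$. It solves the equation across $\R^3$, so its components are harmonic. Their averages over large balls tend to zero, so $w=0$, a contradiction.
\end{proof}

\subsection{Cross-term estimate}

\begin{prop}\label{Prop_Cross}
If $\pi w=0$, then $\|\pi Lw\|_{C^{0,\alpha}}\le c\lambda^{-0.2}\|w\|_{1,1.1}$.
\end{prop}

\begin{proof}
Write $w=(\xi,a)$, and split $a$ into its horizontal and vertical parts $a^h$ and $a^v$. In the tubular neighbourhood the vertical part of $Lw$ is
\[
\delta_I^*(\xi,a^h)-\sum_i(\nabla_ia^v)\circ\gamma_i+O(\rho)\nabla w+O(1)w .
\]
Here $a^h$ is identified with a self-dual $2$--form on the fibre. The last two terms are bounded in $\|\cdot\|_{0,1.1}$, so Proposition~\ref{Prop_IotaPi} applies to them.

Pair the first term with $\kappa s$ and integrate by parts in the fibre. Only $\delta_I\kappa s$ remains, and this is $O(\lambda^2)$ because it comes from the cut-off. By \eqref{Eq_Identities}, the second term gives $-\sum_i\int\langle\nabla_ia^v,\kappa(\gamma_is)\rangle$. Differentiating $\Pi w=0$ along $P$ moves the derivative onto the kernel $\kappa\circ\gamma_i$. By \eqref{Eq_Kappa}, Proposition~\ref{Prop_IotaPi} applies in both cases.
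\end{proof}

\subsection{The extended operator}

Let $\fX$ be the space of tuples $\Xi=(w,z,s,t,\theta)$ such that
\begin{itemize}
\item $w\in C^{1,\alpha}$ satisfies $\pi w=0$ and $\int\langle w,\ts\rangle=0$;
\item $s\in C^{1,\alpha}(V)$ is $L^2$--orthogonal to $\ker\slD$; and
\item $z,t,\theta\in\R$.
\end{itemize}
Let $\fY$ be the space of $C^{0,\alpha}$ pairs of $0$--forms and $1$--forms. Put $n(\Xi):=\|s\|_{C^{1,\alpha}}+|t|+|\theta|$ and
\[
\|\Xi\|_\fX:=\|w\|_{1,1.1}+|z|+\lambda^{0.5}n(\Xi),\qquad\|f\|_\fY:=\|f\|_{0,2.1}+\lambda^{0.5}\|\pi f\|_{C^{0,\alpha}} .
\]
Define $\bL\colon\fX\to\fY$ by
\[
\bL\Xi:=L(w+\iota s)+z\ts+\iota(t\dot\slD\Psi+\theta\Psi\sigma).
\]

\begin{prop}\label{Prop_Inverse}
The operator $\bL$ is invertible, and $\|\bL^{-1}\|\le c$.
\end{prop}

\begin{proof}
Set $f=\bL\Xi$ and $T=\slD s+t\dot\slD\Psi+\theta\Psi\sigma$, so that $f=Lw+z\ts+\iota T+Rs$. By \eqref{Eq_KerD}, $\|T\|_{C^{0,\alpha}}$ is comparable to $n(\Xi)$. Apply $\pi$ and use Propositions~\ref{Prop_Error} and \ref{Prop_Cross}:
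\[
n(\Xi)\le c\big(\|\pi f\|_{C^{0,\alpha}}+\lambda^{-0.2}\|w\|_{1,1.1}+\lambda^{0.8}n(\Xi)\big).
\]
By Propositions~\ref{Prop_IotaPi}, \ref{Prop_Error} and \ref{Prop_Transverse},
\[
\|w\|_{1,1.1}+|z|\le c\big(\|f\|_{0,2.1}+\lambda^{1.1}n(\Xi)\big).
\]
Together these give $\|\Xi\|_\fX\le c\|f\|_\fY+c\lambda^{0.3}\|\Xi\|_\fX$, and the last term can be absorbed. Finally, $\bL$ arises from the index zero operator $L$ by imposing three linear conditions and adding three real variables. So it has index zero.
\end{proof}

\section{Quadratic estimate}

For $\Xi\in\fX$ write $u=(\xi,a)=w+\iota s$ and $A=A_t+a$. Define
\begin{equation}\label{Eq_Main}
\sE(\Xi):=\Big(\rd_{A_0}^*a+z\ts,\ *(F_A\wedge\psi_t)+\rd_A(\xi+\theta\ts)\Big).
\end{equation}
Write $\sE=e_0+\bL+N$, so that $N(0)=0$.

\begin{prop}\label{Prop_Quadratic}
We have $\|e_0\|_\fY\le c\lambda^{1.3}$. For each $C>0$ there is a constant $c_C$ such that $\|\rd N\|\le c_C\lambda^{0.1}$ on the ball $\|\Xi\|_\fX\le C\lambda^{1.3}$.
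\end{prop}

\begin{proof}
By Proposition~\ref{Prop_IotaPi},
\begin{equation}\label{Eq_Y}
\|f\|_\fY\le c\lambda^{-0.7}\|f\|_{0,2.1},\qquad\|f\|_\fY\le c\|f\|_{0,1.1},\qquad\|u\|_{1,1.1}\le c\lambda^{-0.4}\|\Xi\|_\fX .
\end{equation}
In particular, a term that is $O(\lambda^2\rho^{-2})$ has $\fY$--norm at most $c\lambda^{1.3}$. This bounds $e_0$. On the ball we have $n(\Xi)\le c\lambda^{0.8}$. Using \eqref{Eq_Identities}, we split $N$ into three parts.

The first is $e_t-e_0-t\,\iota(\dot\slD\Psi)$. By Proposition~\ref{Prop_Error} its $t$--derivative has $\fY$--norm at most $c(\lambda^{0.5}|t|+\lambda^{1.3})$. So it contributes $c\lambda^{0.8}$ to $\|\rd N\|$.

The second consists of $\theta[a,\ts]$ and of the terms involving $u$ together with $\nu_t$ or $\psi_t-\psi$. Near $P$ these contain no derivatives of $u$, because $\psi_t=\psi$ there. So in $\|\cdot\|_{0,1.1}$ their derivative in the direction $\dot\Xi$ is bounded by
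\[
c\,n(\dot\Xi)\|u\|_{1,1.1}+c\,n(\Xi)\|\dot u\|_{1,1.1}\le c\lambda^{0.4}\|\dot\Xi\|_\fX .
\]

The third is $Q(u,u)=\frac12*([a\wedge a]\wedge\psi)+[a,\xi]$. For the associated bilinear form, Proposition~\ref{Prop_IotaPi} gives
\begin{gather*}
\|Q(w,w')\|_{0,2.1}\le c\lambda^{-0.1}\|w\|_{1,1.1}\|w'\|_{1,1.1},\qquad\|Q(w,\iota s')\|_{0,2.1}\le c\|w\|_{1,1.1}\|s'\|_{C^{0,\alpha}},\\
\|Q(\iota s,\iota s')\|_{0,2.1}\le c\lambda^{0.1}\|s\|_{C^{0,\alpha}}\|s'\|_{C^{0,\alpha}} .
\end{gather*}
For the last term we need more than \eqref{Eq_Y}. Its leading part $*([\kappa s\wedge\kappa s']\wedge\psi_0)$ is horizontal. So its vertical part has coefficients $O(\lambda^4\rho^{-5})$, and
\[
\|\pi Q(\iota s,\iota s')\|_{C^{0,\alpha}}\le c\lambda^{-0.1}\|s\|_{C^{0,\alpha}}\|s'\|_{C^{0,\alpha}} .
\]
In terms of $\|\cdot\|_\fX$ and $\|\cdot\|_\fY$, the three bilinear terms therefore have norms at most $c\lambda^{-0.8}$, $c\lambda^{-1.2}$ and $c\lambda^{-0.9}$. Multiplying by the radius of the ball gives the claim.
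\end{proof}

\section{Conclusion of the proof of Theorem~\ref{Thm_A}}

\begin{prop}\label{Prop_Solution}
For small $\lambda$, and $x\in\sW$ near $x_*$, there are a number $t=t(\lambda,x)=O(\lambda^{0.8})$ and an irreducible $G_2$--instanton $A=A(\lambda,x)$ on $E_\lambda$ for $\psi_x+t\,\rd\eta^\bullet$. Both depend smoothly on $(\lambda,x)$. As $\lambda\to0$ and $x\to x_*$, these instantons bubble along $P$ as described in Theorem~\ref{Thm_A}.
\end{prop}

\begin{proof}
By Propositions~\ref{Prop_Inverse} and \ref{Prop_Quadratic}, the map $\Xi\mapsto-\bL^{-1}(e_0+N(\Xi))$ is a contraction of a ball of radius $C\lambda^{1.3}$ into its interior. Its fixed point solves $\sE(\Xi)=0$, and $\rd\sE$ is invertible there. The solution is smooth by elliptic regularity. It depends smoothly on $(\lambda,x)$ by the implicit function theorem.

Since $\rd_A(F_A\wedge\psi_t)=0$, the second component of \eqref{Eq_Main} gives $\rd_A^*\rd_A(\xi+\theta\ts)=0$. Hence $\rd_A(\xi+\theta\ts)=0$ and $F_A\wedge\psi_t=0$.

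The bound on $\Xi$ gives
\[
|F_A-F_{A_0}|\le c\big(\lambda^{1.3}\rho^{-2.1}+\lambda^{2.8}\rho^{-4}+\lambda^{0.8}\big).
\]
This tends to zero in $L^2$, and it is $o(\lambda^{-2})$ pointwise. So the convergence statements, and the formula for $c_2$, follow from \eqref{Eq_Curv} and interior elliptic estimates. Along $P$ the curvature $F_A$ has rank three, like that of the instanton of charge one. In particular, $A$ is irreducible.
\end{proof}

\begin{prop}\label{Prop_Unobstructed}
If $\partial_\lambda t(\lambda,x)\neq0$, then $A(\lambda,x)$ is unobstructed. There are points $(\lambda,x)$ arbitrarily close to $(0,x_*)$ at which $\partial_\lambda t\neq0$.
\end{prop}

\begin{proof}
As $A$ is irreducible, $\xi+\theta\ts=0$. Since $\rd\sE$ is onto, the image of
\[
(\dot\xi,\dot A)\mapsto\rd_A\dot\xi+*(\rd_A\dot A\wedge\psi_t)
\]
together with the single form $*(F_A\wedge\rd\eta^\bullet)$ spans all $1$--forms. Differentiating the instanton equation in $\lambda$ gives
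\[
\rd_A(\partial_\lambda A)\wedge\psi_t+(\partial_\lambda t)\,F_A\wedge\rd\eta^\bullet=0 .
\]
If $\partial_\lambda t\neq0$, that form therefore lies in the image. Then the map is onto, which says that $H^2=0$.

Suppose that $\partial_\lambda t=0$ for all small $\lambda$ and all $x\in\sW$ near $x_*$. Since $t\to0$ as $\lambda\to0$, it follows that $t\equiv0$. At $x=x_*$, the form $a=\partial_\lambda A$ then satisfies $\rd_Aa\wedge\psi=0$. For $\eta\in T_{x_*}\sW$, the derivative $\dot A$ in the direction $\eta$ satisfies $\rd_A\dot A\wedge\psi=-F_A\wedge\rd\eta$. Hence
\[
\partial_\lambda\int_Y\tr(F_A\wedge F_A)\wedge\eta=2\int_Y\tr(a\wedge F_A)\wedge\rd\eta=-2\int_Y\tr(a\wedge\rd_A\dot A)\wedge\psi=0 .
\]
The form $\eta$ is supported away from $P$. Letting $\lambda\to0$ we conclude that
\[
\int_Y\big(\tr(F_A\wedge F_A)-\tr(F_{B_0}\wedge F_{B_0})\big)\wedge\eta=0\quad\text{for all }\eta\in T_{x_*}\sW .
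\]
Since $F_{B_0}=kF\sigma$, it follows from \eqref{Eq_Key} that $F_A$ has rank at most one on $U_0$. By Corollary~\ref{Cor_UCP}(2) it has rank at most one everywhere. But it has rank three along $P$.
\end{proof}

Choose $(\lambda_i,x_i)\to(0,x_*)$ with $\partial_\lambda t(\lambda_i,x_i)\neq0$, and set
\[
A_i:=A(\lambda_i,x_i),\qquad\psi_i:=\psi_{x_i}+t(\lambda_i,x_i)\,\rd\eta^\bullet,\qquad\psi_\infty:=\psi_{x_*}.
\]
The bundles $E_{\lambda_i}$ are all isomorphic. Every perturbation made after $P$ became unobstructed is exact and supported in $U$. This proves Theorem~\ref{Thm_A}.\qed

\begin{proof}[Proof of Corollary~\ref{Cor_B}]
By the implicit function theorem and second countability, the pairs $(\psi,P)$ with $P$ unobstructed are covered by countably many continuous families $\psi\mapsto P_\psi$, each defined on an open set $\sO$ of tamed structures. Let $\sO_n\subset\sO$ consist of those $\psi$ which admit an irreducible, unobstructed instanton $A$ with the stated Chern class, for some $k\geq n$, and with
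\[
\big\|(|F_A|^2-|F_{B_k}|^2)\vol-8\pi^2\delta_{P_\psi}\big\|_{(C^1)^*}<1/n .
\]
The set $\sO_n$ is open by the implicit function theorem, and it is dense in $\sO$ by Theorem~\ref{Thm_A}. The countably many sets $\sO\setminus\sO_n$ are thus nowhere dense. Every $\psi$ outside their union has the required property.
\end{proof}

\end{document}
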